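# Homogeneous homology manifolds, and a homology manifold with no normal bundle

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge7$ we construct topologically homogeneous compact ENRs that are not manifolds. Thus the Bing–Borsuk conjecture is false in these dimensions. We also construct a simply connected ENR homology $7$-manifold whose Spivak fibration has no Euclidean bundle reduction. This disproves the reduction theorem stated by Ferry and Pedersen.

## 1. Introduction

A *homology $n$-manifold* will mean a compact Euclidean neighbourhood retract (ENR) with the local homology of $\mathbb R^n$. These are the ENRs with arbitrarily well controlled Poincaré duality over themselves. Adams-Florou [AF] studies this criterion for polyhedra, and asks when maps of non-manifolds are close to homeomorphisms.

The difficult cases are not polyhedra. Quinn [Q] attached to a homology manifold a local index in $1+8\mathbb Z$, equal to $1$ for manifolds. Bryant, Ferry, Mio and Weinberger [BFMW] realized every index in dimensions at least six. We address two basic questions about these exotic spaces: can they be homogeneous, and must they have normal bundles?

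**Theorem A.** *For every $n\ge7$ and $\kappa\in\mathbb Z$ there is a homology $n$-manifold $X\simeq S^n$ of Quinn index $1+8\kappa$ whose homeomorphism group acts transitively. For $\kappa\ne0$, it is a homogeneous compact ENR that is not a manifold.*

**Theorem B.** *There is a simply connected homology $7$-manifold $X$ such that every map from a closed oriented topological $7$-manifold to $X$ has degree divisible by $3$. In particular, the Spivak fibration of $X$ has no reduction to $\mathrm{BTop}$.*

Products with tori give non-reducible examples in all dimensions $n\ge7$. Dimension seven is optimal for the degree statement, since Thom showed that homology classes of lower degree are represented by manifolds.

**Previous results.** Bing and Borsuk [BB] proved that homogeneous ENRs of dimension at most two are manifolds, and their conjecture asserts this in all dimensions. In [BFMW] it is conjectured instead that high-dimensional homology manifolds with the disjoint disks property are homogeneous. Bryant and Ferry announced counterexamples to the Bing–Borsuk conjecture for $n\ge6$ in 2018, and later revised their manuscript; see [V]. The first announcement is theirs. To my knowledge it remains unpublished, and the homogeneity question is listed as open in [LV]. Our proof does not use their work. We do not prove that every homology manifold with the disjoint disks property is homogeneous.

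Ferry and Pedersen [FP, Theorem 16.6] stated that the Spivak fibration of every homology manifold reduces to $\mathrm{BTop}$. Hebestreit, Land, Weiss and Winges [HLWW] showed that this is incompatible with the main theorem of [BFMW] as originally stated. They expected the reduction theorem to be false, but left this open; see also [LV]. Theorem B settles the question. They also record Weinberger's suggestion that Poincaré complexes made of two manifold pieces should be an accessible case, and our example is of this kind.

**Method.** As in [BFMW], we approximate homology manifolds by two manifolds glued along a controlled homotopy equivalence. The main new ingredient is an amalgamation theorem, Theorem 6.2. We move the singularities of two approximations to the same place, and show that their manifold parts then become homeomorphic. A back-and-forth argument in the style of projective Fraïssé limits [IS] gives Theorem A. Theorem B needs only Sections 2–5.

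## 2. Conventions and quoted results

Fix $n\ge7$. Control spaces are compact connected metric ENRs. Manifolds are topological and oriented. A *$2$-complex* is finite and has dimension at most two. A *homotopy sphere* is an oriented ENR homotopy equivalent to $S^n$. Homotopy equivalences between oriented spaces have degree one.

### Control

For spaces mapping to $B$, sizes are measured in $B$. A *$\delta$-homotopy* has tracks of diameter less than $\delta$. A *$\delta$-equivalence* and its homotopy inverse commute with the control maps up to $\delta$, and the two homotopies to the identity move points by less than $2\delta$. With this convention, sizes add under composition.

**The symbol $\delta^+$** denotes a bound that tends to zero with $\delta$. It may change from line to line. It depends only on $n$ and on data fixed before $\delta$, such as the control space. Statements involving $\delta^+$ are asserted for sufficiently small $\delta$.

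A map $f:E\to Y$, with $Y$ over $B$, is *$UV^k(\delta)$ over $B$* if it has the following lifting property. For a polyhedral pair $(L,L_0)$ of dimension at most $k+1$, any map $L\to Y$ with a given lift on $L_0$ lifts after a $\delta$-homotopy rel $L_0$. If $B$ is not mentioned, then $B=Y$. We use these standard facts, each with a bounded loss of control.

- Controlled equivalences have the property. It is preserved by small homotopies, composition, and pushout along a cofibration.
- If $f$ and $gf$ have the property, so does $g$.
- A map of ENRs whose point inverses are $k$-connected polyhedra is $UV^k(\delta)$ for all $\delta$ [L].
- Every map from a $2$-complex to $Y$ extends to a $UV^1(\delta)$ map from a larger $2$-complex. We call such a map a *$\delta$-skeleton* of $Y$.

### General position

Embedded polyhedra are tame. We use general position in $n$-manifolds in the following forms; see [DV].

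- Polyhedra of dimension at most three can be embedded, and made disjoint, by arbitrarily small changes.
- A homotopy between embeddings of a $2$-complex can be replaced by a compactly supported ambient isotopy with nearby tracks.
- Let $F$ be a parallelizable $n$-dimensional regular neighbourhood of a polyhedron $L$ of dimension at most three. A nullhomotopic map of $L$ can be approximated by one that extends to an oriented embedding of a neighbourhood of $L$ in $F$. This also uses immersion theory.

### The controlled Bestvina–Walsh theorem

**Theorem 2.1** ([BFM]). *Let $W$ be a compact connected $n$-manifold and $Y$ an ENR over $B$. If $f:W\to Y$ is $UV^2(\delta)$ over $B$, then for every $\mu>0$ it is $c\delta$-homotopic over $B$, rel $\partial W$, to a $UV^2(\mu)$ map. The constant $c$ is universal.*

The relative form follows from the absolute one. Apply the latter to
$$W\cup(\partial W\times I)\to Y\cup_f(\partial W\times I),$$
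adding the control coordinate $(x,t)\mapsto \Lambda t\,(f(x),1)$ on the collar. Here $Y$ lies in Euclidean space and $\Lambda$ is large. Now collapse the collar in the target. On $\partial W$ the resulting homotopy is arbitrarily small in $Y$, so it can be made stationary there.

### Controlled surgery

Let $\mathbb L$ be the simply connected surgery spectrum, with homotopy groups $L_j$. Let $P$ be a compact $d$-manifold, $d\ge5$, with a map $a:P\to B$. A *$\delta$-structure* is a $\delta$-equivalence $h:\widetilde P\to P$ rel boundary, where $\widetilde P$ is a manifold with boundary $\partial P$. Its normal invariant lies in $[P/\partial P,G/\mathrm{Top}]\cong H_d(P;\mathbb L\langle1\rangle)$, and so has an image in $H_d(B;\mathbb L)$ [R].

The controlled surgery sequence says the following.

**Theorem 2.2** ([PQR, Theorem 1 and §§4–5]). *Suppose $a$ is $UV^1(\delta)$. With bounds depending only on $B$ and $d$:*

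1. *The normal invariant of a $\delta$-structure vanishes in $H_d(B;\mathbb L)$. Every normal invariant vanishing there is realized by a $\delta^+$-structure.*
2. *A normal cobordism rel boundary between $\delta$-structures has an additive obstruction in $H_{d+1}(B;\mathbb L)$. Every element is realized by a cobordism from any given $\delta$-structure to a $\delta^+$-structure.*
3. *If a cobordism from $h$ to $h'$ has zero obstruction, then $h$ is $\delta^+$-homotopic rel boundary to $h'\varphi$ for a homeomorphism $\varphi$.*

The obstruction is represented by the quadratic kernel of the cobordism. Even when $a$ is not $UV^1(\delta)$, we say that a $\delta$-structure has *class* $\sigma\in H_{d+1}(B;\mathbb L)$ if it has a normal cobordism to the identity whose kernel is $\delta$-cobordant to a $\delta$-controlled assembly of $\sigma$. With the corresponding change of scale, this notion is preserved by small changes of $a$, by extension by the identity to a larger manifold, and by pushing forward along $B\to B'$. For $a$ as in Theorem 2.2, two structures of the same class satisfy the conclusion of (3).

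For a homotopy sphere $Y$,
$$H_n(Y;\mathbb L)=L_n\oplus\mathbb Z,\qquad H_{n+1}(Y;\mathbb L)=L_{n+1}.$$
Write $\kappa[Y]=(0,\kappa)$. "Class $\kappa$" means class $\kappa[Y]$.

## 3. Slit spaces

A *block* is a product $N=P\times I$, where $P$ is an $(n-1)$-dimensional regular neighbourhood of a $2$-complex $K$, its *spine*. A *twist* on $N$ is a homotopy equivalence $h:\widetilde P\to P$ rel boundary from a manifold. Replacing the top face of $\partial N$ by $\widetilde P$ gives a closed manifold $\widetilde\partial N$. Extension by the identity gives $h:\widetilde\partial N\to\partial N$.

A map $N\to B$ is *$\delta$-thin* if the regular neighbourhood deformation of $N$ onto $K$ is a $\delta$-homotopy. It is *$\delta$-fine* if, in addition, $h$ is a $\delta$-structure. It has class $\sigma$ if $h$ does.

Thickening a fine skeleton in $\mathbb R^{n-1}$ and applying Theorem 2.2(2) gives:

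**(3.0)** For every homotopy sphere $Y$ and every $\delta$, there is a simply connected parallelizable twisted block with a $\delta$-fine map to $Y$ of class $\kappa$.

A *slit space* is an adjunction space
$$Z=W\cup_hN,$$
where $W$ is a compact $n$-manifold with boundary $\widetilde\partial N$. It is an $n$-dimensional ENR. Put $Z^\circ=\operatorname{int}W$. A map $p:Z\to B$ is $\delta$-fine, or has class $\sigma$, if $p|N$ does. A $\delta$-fine map is:

- a *$\delta$-model* if it is a homotopy equivalence and is $UV^2(\delta)$;
- a *$\delta$-approximation* if it is a $\delta$-equivalence over $B$.

**Lemma 3.1.** *If $Z\to B$ is $\delta$-fine, then $W\to Z$ and $Z^\circ\to Z$ are $UV^2(\delta^+)$ over $B$.*

*Proof.* A $3$-complex in $N$ can be moved off the spine and then pushed to $\partial N$ with small tracks. So $\partial N\to N$ is $UV^2(\delta^+)$. Compose with $h$ and push out along $\partial W\subset W$. ∎

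**Lemma 3.2 (enlarging the block).** *Let $Z\to B$ be $\delta$-fine. Let $N'=P'\times I\subset Z^\circ$ be a $\delta$-thin block, possibly empty. Let $\tau:T\to Z$ be a map of a $2$-complex extending the inclusions of the two spines.*

*Then attaching handles of index at most two and size $\delta^+$ to $P\sqcup P'$ gives a block $N^+=P^+\times I\subset Z$ with a map $\rho:N^+\to T$ such that:*

- *$\rho$ is as thin, as finely $UV^1$, and as close on $N\sqcup N'$ to the spine retractions as we wish;*
- *$\tau\rho$ is $\delta^+$-homotopic to the inclusion.*

*Proof.* Triangulate $T$ finely and treat its new $j$-simplices for $j=0,1,2$ in turn. Lift each attaching sphere, arbitrarily accurately over $T$, to the boundary of the part of $P^+$ already constructed. By Lemma 3.1 and general position, represent the simplices by disjoint disks in the manifold part, with boundaries on the side of the block. Thicken each disk to $D^j\times D^{n-1-j}\times I$. The $I$-direction extends over the disk because $\pi_{j-1}(S^{n-j-1})=0$. There are only three rounds, so the total error over $B$ is $\delta^+$. ∎

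We may then regard $Z$ as a slit space with block $N^+$ and twist $h\cup\mathrm{id}$.

An equivalence $Z\to Z'$ is an *isomorphism near* $T\subset Z^\circ$ if it takes a neighbourhood of $T$ homeomorphically onto an open subset of $Z'^\circ$. We require that the map, its inverse and the homotopies preserve the complements of these open sets, and that the homotopies be stationary on the open sets.

For slit spaces over $B$, define $D(Z,Z')$ to be the infimum of those $\delta$ with the following property: for every $2$-complex $T$ in $Z^\circ$ or in $Z'^\circ$, some $\delta$-equivalence between them is an isomorphism near $T$.

This is a pseudometric, possibly infinite. Isomorphic slit spaces over $B$ have distance zero. Changing the control map by $\delta$ moves a slit space by at most $\delta$.

**Lemma 3.3.** *Let $Z\to B$ be $\delta$-fine. Each of the following moves it by at most $\delta^+$ in $D$:*

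1. *enlarging its block by handles of index at most two and size $\delta$;*
2. *changing its twist by a $\delta$-homotopy rel boundary.*

*In (2) there is a $\delta^+$-equivalence $e:Z'\to Z$ that is the identity on $N$ and restricts to a $\delta^+$-equivalence of the complements of $\operatorname{int}N$, rel $\partial N$. We control $Z'$ through $e$.*

*Proof.* For (1), move a given $2$-complex off the cores of the new handles, then push it out of the handles. This gives a small ambient isotopy of $Z^\circ$. For (2), insert the homotopy in a collar of $\partial W$. The collar can be chosen to miss any given $2$-complex in $Z^\circ$. ∎

**Lemma 3.4 (making a model).** *Let $Y$ lie over $B$. Let $q:Z\to Y$ be a homotopy equivalence that is $\delta$-fine and $UV^2(\delta)$ over $B$. Suppose $q|N$ is $\delta$-homotopic over $B$ to a $\mu$-fine map $a:N\to Y$. Then $q$ is $\delta^+$-homotopic over $B$ to a $\mu^+$-model extending $a$. The bound $\delta^+$ is independent of $Y$.*

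*Proof.* By homotopy extension, assume $q|N=a$. Lemma 3.1 shows that $q|W$ is $UV^2(\delta^+)$ over $B$. Use Theorem 2.1 to make it $UV^2(\mu)$ rel boundary. Lemma 3.1, now over $Y$, shows that the resulting map on $Z$ is $UV^2(\mu^+)$. ∎

## 4. Refinement and limits

**Proposition 4.1.**

1. *Let $p:Z\to B$ be a $\delta$-model. For every $\mu>0$ there is a $\mu$-model $q:Z'\to Z$ that is a $\delta^+$-equivalence over $B$, with $D(Z',Z)<\delta^+$ over $B$. If $p$ has class $\kappa$, then $q$ can be chosen to have class $\kappa$.*
2. *Let $Z$ be a simply connected slit space whose twist has normal invariant vanishing in $H_{n-1}(Z;\mathbb L)$. Then $\mu$-models $Z'\to Z$ exist for every $\mu>0$.*

*Proof.* For (1), extend the spine to a very fine skeleton $\tau:T\to Z$. Enlarge the block by Lemma 3.2 and put $a=\tau\rho$. Then $a$ is arbitrarily thin and arbitrarily finely $UV^1$ over $Z$, and $pa$ is $UV^1(\delta^+)$.

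The normal invariant of $h\cup\mathrm{id}$ vanishes in $H_{n-1}(B;\mathbb L)$, hence in $H_{n-1}(Z;\mathbb L)$. So $h\cup\mathrm{id}$ is normally cobordant to an arbitrarily fine structure $h'$ over $Z$. Since $H_n(Z;\mathbb L)\to H_n(B;\mathbb L)$ is onto, Theorem 2.2(2) lets us alter $h'$ so that this cobordism has zero obstruction over $B$. When $p$ has class $\kappa$, we simply choose $h'$ of class $\kappa[Z]$.

Thus $h\cup\mathrm{id}$ is $\delta^+$-homotopic to $h'\varphi$ for a homeomorphism $\varphi$. Reglue using $h'\varphi$, and apply Lemma 3.4 to the equivalence $e$ of Lemma 3.3.

For (2), use the same argument with $B$ a point. The required vanishing is now the hypothesis. ∎

**Lemma 4.2.** *Let $E_0\leftarrow E_1\leftarrow\cdots$ be ENRs of dimension at most $n$. Suppose each bonding map $q_j:E_{j+1}\to E_j$ is an $\varepsilon_j$-equivalence over $E_j$, and*
$$0\le d(x,y)-d(q_jx,q_jy)\le\varepsilon_j,\qquad b_j:=\sum_{i\ge j}\varepsilon_i<\infty .$$
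*Then the inverse limit $E$, with metric $\lim d(x_j,y_j)$, is an ENR of dimension at most $n$. The projection $r_j:E\to E_j$ is an $O(b_j)$-equivalence. It and its inverse $s_j$ change distances by $O(b_j)$.*

The metric condition can always be arranged by adding a metric of small diameter to $d(q_jx,q_jy)$.

*Proof.* Let $\bar q_j$ be the controlled inverses. For fixed $i$, the projections to $E_i$ of $\bar q_k\cdots\bar q_j$ converge uniformly as $k\to\infty$. They define $s_j:E_j\to E$ with $s_j=s_{j+1}\bar q_j$.

Concatenating the homotopies $q_k\bar q_k\simeq\mathrm{id}$ gives an $O(b_j)$-homotopy $r_js_j\simeq\mathrm{id}$. The homotopies $\bar q_kq_k\simeq\mathrm{id}$ give homotopies $s_kr_k\simeq s_{k+1}r_{k+1}$ that stay within $O(b_k)$ of the identity. Their infinite concatenation is an $O(b_j)$-homotopy $s_jr_j\simeq\mathrm{id}$.

Hence $E$ is dominated by ANRs with arbitrarily small control, and is an ANR by Hanner's theorem. Inverse limits do not raise dimension. The distance estimates follow from the metric condition. ∎

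**Proposition 4.3.** *Let $Z\to Y$ be a $\delta$-model. There are an ENR $X$ of dimension at most $n$, a homotopy equivalence $X\to Y$, and a $D$-Cauchy sequence of $\delta_j$-approximations $Z_j\to X$, with $\delta_j\to0$, such that $D(Z_j,Z)<\delta^+$ over $Y$. If $Z\to Y$ has class $\kappa$, so do the approximations.*

*Proof.* Put $Z_{-1}=Y$ and $Z_0=Z$. Given the model $Z_j\to Z_{j-1}$, give $Z_j$ the pulled-back pseudometric plus a metric of diameter at most $2^{-j}\delta$. Use Proposition 4.1 to obtain a model $Z_{j+1}\to Z_j$. Choose it so fine that the next application of that proposition has error less than $2^{-j-1}\delta$.

Lemma 4.2 applies to $Z_0\leftarrow Z_1\leftarrow\cdots$. Let $X$ be the limit and use the maps $s_j:Z_j\to X$. Up to error $O(2^{-j}\delta^+)$, the map $s_j$ factors as the model $Z_j\to Z_{j-1}$ followed by $s_{j-1}$, and $s_{j-1}$ preserves distances. Therefore fineness, the class, and the summable bounds on $D(Z_{j+1},Z_j)$ all transfer to $X$. Summing those bounds over $Y$ gives $D(Z_j,Z)<\delta^+$. ∎

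**Lemma 4.4.** *An ENR $X$ with $\delta$-approximations for every $\delta$ is a homology $n$-manifold. If they have class $\kappa$, its Quinn index is $1+8\kappa$, with the appropriate sign convention.*

*Proof.* Gluing two manifolds along a $\delta$-equivalence of their boundaries gives a $\delta^+$-Poincaré space; this is the controlled Mayer–Vietoris argument of [BFMW, Proposition 4.6]. Thus $X$ has arbitrarily well controlled duality and is a homology manifold [HR, Theorem 1.1].

In the second case, insert the normal cobordism defining the class between $W$ and $N$. This gives a closed manifold with a degree one normal map to $Z$, and hence to $X$, whose controlled obstruction is $\kappa[X]$. The Quinn index is one plus eight times the $L_0$-component of this obstruction [Q], [BFMW, §3]. The normal map is explicit, so the reduction theorem of [FP] is not used. ∎

## 5. Proof of Theorem B

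Take $n=7$, $P=S^2\times D^4$ and $N=P\times I$. Then $P/\partial P\simeq S^4\vee S^6$. On $S^4$ choose the generator of $\pi_4(G/O)$, whose first Pontryagin class is $\pm48$. On $S^6$ choose the element of $\pi_6(G/O)\cong L_6$ that makes the surgery obstruction vanish. Surgery gives a smooth twist $h:\widetilde P\to P$.

The manifold $V=\widetilde\partial N$ is spin and homotopy equivalent to $S^2\times S^4$. For a generator $x\in H^2(V)$,
$$x^3[V]=0,\qquad p_1x[V]=\pm48 .$$

**A filling of $V$.** The group $\Omega_6^{\rm Spin}(\mathbb{CP}^\infty)\cong\Omega_4^{{\rm Spin}^c}\cong\mathbb Z^2$ is detected by the numbers $(x^3,p_1x)$. Let $c_k$ be the class of $\mathbb{CP}^3$ with $k$ times its hyperplane class. Its numbers are $(k^3,4k)$, so
$$3(c_2-c_{-1})-(c_3-c_0)$$
has numbers $(0,24)$. Both differences vanish in $\Omega_6^{\rm Spin}(K(\mathbb Z/3,2))$. Hence $(V,x\bmod3)$ bounds a spin manifold $W$ over $K(\mathbb Z/3,2)$.

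After surgery on interior spheres of dimension at most two, $W$ is simply connected and $\pi_2(W)\to\mathbb Z/3$ is an isomorphism. Put $Z=W\cup_hN$. It is simply connected, and $\pi_2(Z)=\mathbb Z/3$ is generated by the spine $S^2$ of $N$.

**Realization.** Let $\nu\in H_6(P;\mathbb L)$ be the normal invariant of $h$. Its component in $L_6$ is zero, so it lies in $\widetilde H_6(S^2;\mathbb L)$. Its image in $H_6(Z;\mathbb L)$ is therefore killed by $3$.

After inverting $2$, that image is the difference of the images of the $\mathbb L$-theory fundamental classes of $V$ and $\partial N$ [R, §§16–18]. Both vanish, because both manifolds bound over $Z$. So the image of $\nu$ is also killed by a power of $2$, and is zero.

Propositions 4.1(2) and 4.3 and Lemma 4.4 now give a homology manifold $X\simeq Z$.

**Degrees.** Use oriented topological bordism, and define
$$\chi:\Omega_7(Z,N)\xrightarrow{\partial}\Omega_6(N)=\Omega_6(S^2)\longrightarrow\mathbb Z,$$
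where the last map is the signature of a transverse point inverse. The signature theorem gives $\chi[W,V]=\pm16$.

The pair $(Z,N)$ is $2$-connected and $\Omega_1=\Omega_2=\Omega_3=0$. By the Atiyah–Hirzebruch spectral sequence, the kernel of $\Omega_7(Z,N)\to H_7(Z,N)$ is the image of $H_3(Z,N)\otimes\Omega_4$. Since $H_3(Z,N)\to H_2(N)=\mathbb Z$ has image $3\mathbb Z$, the values of $\chi$ on this kernel are divisible by $3$.

If $M$ is closed and $M\to Z$ has degree $d$, then $[M]-d[W,V]$ lies in the kernel and $\chi[M]=0$. Thus $3$ divides $16d$, and hence $d$. Finally, a reduction of the Spivak fibration would give a degree one map from a closed manifold by transversality. ∎

## 6. Amalgamation

### Moving the slit

Fix a map of ENRs $c:C\to\Pi$ and a class $\sigma\in H_n(C;\mathbb L)$. Let $p:Z\to\Pi$ be a slit space over $\Pi$.

A *$\delta$-web* is a $\delta$-skeleton $t:S\to C$ together with a map $\tau:S\to Z$ such that $d(p\tau,ct)<\delta$. It *carries* a twisted block $N'\subset Z$ if there is a map $\lambda:N'\to S$ such that $\tau\lambda$ is $\delta$-homotopic to the inclusion and $t\lambda$ is $\delta$-fine of class $\sigma$.

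**Lemma 6.1.** *Suppose a $\delta$-web carries both the block $N$ of $Z$ and a twisted block $(N',h')$ in $Z^\circ$. Then there is a slit space $Z'$ with twisted block $(N',h')$, and a $\delta^+$-equivalence $e:Z'\to Z$, with $D(Z',Z)<\delta^+$ over $\Pi$. The map $e$ is the identity on $N'$ and a $\delta^+$-equivalence of the complements of $\operatorname{int}N'$, rel $\partial N'$.*

*Proof.* Let $T$ be a fine $2$-skeleton of the mapping cylinder of the map from the two spines to $S$. It maps to $C$ as a $\delta^+$-skeleton. The given homotopies map it to $Z$, extending the inclusions of the spines.

Lemma 3.2 gives a block $P^+\times I$ containing both blocks, with a $UV^1(\delta^+)$ map $P^+\to C$. The structures $h\cup\mathrm{id}$ and $h'\cup\mathrm{id}$ on $P^+$ both have class $\sigma$. By Theorem 2.2, the first is $\delta^+$-homotopic to $(h'\cup\mathrm{id})\varphi$ for a homeomorphism $\varphi$.

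Reglue using the latter map. It is a homeomorphism over the complement of the top face of $N'$, so the result is a slit space with block $N'$. We have enlarged a block, changed the twist by a small homotopy, and reversed an enlargement. Lemma 3.3 gives the estimates. ∎

For a $\delta$-approximation $Z\to C=\Pi$, any $\delta$-skeleton of $C$ lifts to a $\delta^+$-web. This web carries every block in $Z$ that is $\delta$-fine of class $\sigma$: lift its spine to the skeleton, and lift the resulting homotopy to $Z$.

### The theorem

Fix $\kappa$. A *$\kappa$-sphere* is a homotopy sphere $X$ of dimension at most $n$, together with a $D$-Cauchy sequence of $\delta_j$-approximations $(Z_j,p_j)$ of class $\kappa$, where $\delta_j\to0$.

These exist. Take a block as in (3.0) over $S^n$. Its class vanishes in $L_n$, so ordinary simply connected surgery shows that its twist is homotopic rel boundary to a homeomorphism. Embed the block in $S^n$ and reglue by the twist. The result is homotopy equivalent to $S^n$. Now apply Lemma 3.4 with $B$ a point, and then Proposition 4.3.

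The *size* of a degree one map $f:X'\to X$ of $\kappa$-spheres is
$$|f|=\lim_jD\big((Z'_j,fp'_j),(Z_j,p_j)\big).$$
Identity maps have size zero. A map of size less than $\delta$ is a $\delta^+$-equivalence, with bound depending only on its target. For fixed $f$, the triangle inequality and uniform continuity give
$$|fg|\le|f|+\eta^+\qquad\text{if }|g|<\eta. \tag{1}$$

**Theorem 6.2.** *Let $B$ be a $\kappa$-sphere and put $m=2n+4$. Let $f_i:X_i\to B$, for $i=0,1$, be maps of $\kappa$-spheres of size less than $\delta$. Let $v\in X_1$, and let $R\subset X_0$ be compact with $f_0(R)$ within $\delta$ of $f_1(v)$.*

*For every $\eta>0$ there are a $\kappa$-sphere $X$ and maps*
$$g_0:X\to X_0,\qquad g_1,\dots,g_m:X\to X_1$$
*of size less than $\eta$, such that:*

1. *$d(f_0g_0,f_1g_k)<\delta^+$ for all $k\ge1$, where $\delta^+$ depends only on $B$ and $\delta$;*
2. *whenever $g_0(x)\in R$, some $g_k(x)$ with $k\ge1$ lies within $\eta$ of $v$.*

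Conclusion (1) will produce homeomorphisms. Conclusion (2) will ensure that they can move every point where we wish.

*Proof.* Decrease $\eta$ so that the open $\eta/4$-ball $V$ about $v$ has image of diameter less than $\delta$ in $B$. Choose compact neighbourhoods $R_1$ of $R$ and $R_2$ of $R_1$, with $f_0(R_2)$ within $2\delta$ of $f_1(v)$.

There is a homotopy equivalence $u:X_0\to X_1$ with $d(f_1u,f_0)<\delta^+$ and $u=v$ near $R_2$. Indeed, compose $f_0$ with a controlled inverse of $f_1$. Near $R_2$ this map is $\delta^+$-homotopic over $B$ to the constant $v$, and the homotopy extends.

We use a second, much smaller scale $\mu$. Bounds $\mu^+$ may depend on all the data above and on the space $C$ of Step 4, which is independent of $\mu$. Bounds $\delta^+$ are measured over $B$ and are independent of $\mu$ once $\mu$ is small.

**Step 1: a common slit.** Choose $\mu$-approximations $Z_i\to X_i$ from the given sequences. Take them so far out that they are within $\mu$ of all later terms, and that $D(Z_0,Z_1)<2\delta$ over $B$.

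By (3.0), choose a simply connected parallelizable twisted block $(N,h)$, with spine $K$, and a $\mu$-fine map $a:N\to X_0$ of class $\kappa$. Embed $N$ in $Z_0^\circ$ so that its map to $X_0$ is $\mu^+$-close to $a$.

There is a $2\delta$-equivalence $Z_0\to Z_1$ over $B$ that is an isomorphism near $K$. We can also embed $K$ in $Z_1^\circ$ so that its map to $X_1$ is $\mu^+$-close to $ua$. These two embeddings in $Z_1^\circ$ are $\delta^+$-close over $B$. Since $Z_1^\circ\to B$ is $UV^2(\delta^+)$, they are $\delta^+$-homotopic, hence $\delta^+$-isotopic.

Apply this isotopy and shrink $N$ towards $K$. We now have a copy of $N$ in each $Z_i^\circ$, lying over $a$ and $ua$ respectively up to $\mu^+$. The complements of their interiors are $\delta^+$-equivalent rel $\partial N$.

Both copies have class $\kappa$. Apply Lemma 6.1 over each $X_i$. This gives $\mu^+$-approximations
$$Z_i'=W_i\cup_hN\longrightarrow X_i,\qquad D(Z_i',Z_i)<\mu^+ .$$
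The spaces $W_i\cup_h\partial N$ are still $\delta^+$-equivalent over $B$, rel $\partial N$.

**Step 2: the manifold parts are homeomorphic.** Push out this equivalence along a controlled inverse $\partial N\to\widetilde\partial N$ of $h$. We obtain a $\delta^+$-equivalence $W_0\to W_1$ that is the identity on their common boundary $\widetilde\partial N$.

Since $K$ is a simply connected $2$-complex,
$$W_1/\partial W_1=Z_1'/N\simeq S^n\vee\bigvee S^3 .$$
As $\pi_3(G/\mathrm{Top})=0$, normal invariants rel boundary are detected by the ordinary surgery obstruction in $L_n$. Our equivalence is therefore normally cobordant to the identity.

The obstruction of this cobordism lies in $H_{n+1}(B;\mathbb L)=L_{n+1}$. Cancel it by connected sum with closed Milnor or Kervaire manifolds. By Lemma 3.1, $W_1\to B$ is $UV^1(\delta^+)$. Theorem 2.2 thus gives a homeomorphism $W_0\to W_1$ rel boundary, commuting with the maps to $B$ up to $\delta^+$.

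Use it to identify $Z_0'$ and $Z_1'$ with a single slit space $Z$. We have $\mu^+$-approximations
$$p_0:Z\to X_0,\qquad p':Z\to X_1,\qquad d(f_0p_0,f_1p')<\delta^+ .$$
Since $h$ is homotopic to a homeomorphism, $Z^\circ$ is a proper open subset of a closed manifold homotopy equivalent to $S^n$. By the Poincaré conjecture in dimension $n$, we may regard it as an open subset of $\mathbb R^n$.

**Step 3: the covering condition.** Put $G=p'^{-1}(V)$. Because $u=v$ near $R_2$, the compact set $p_0^{-1}(R_2)\setminus G$ misses $N$. Remove a thin boundary collar from the manifold part. This gives a compact manifold $W'\subset Z^\circ$ whose interior contains that set and meets $G$.

For $1\le k\le m$, take the cubical grid with vertices
$$\zeta\big(\mathbb Z^n+\tfrac km(1,\dots,1)\big),$$
and shrink each closed cube by $\zeta/3m$ on every side. Each point lies in a shrunken cube of all but at most $n$ of the grids, since each coordinate excludes at most one $k$. This is the covering device of Kolmogorov and Ostrand.

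Select the shrunken cubes that meet $W'\cap p_0^{-1}(R_2)$. For small $\zeta$ they lie in $Z^\circ$, and those not contained in $G$ lie in $\operatorname{int}W'$. For fixed $k$, join the latter cubes to $G$ by disjoint arcs in $\operatorname{int}W'$, of size $\delta^+$ over $B$, avoiding the other selected cubes of that grid. Shrink these cubes and push them along the arcs.

This gives a homeomorphism $\varphi_k$ of $Z$, supported in $W'$ and of size $\delta^+$ over $B$, that maps every selected cube of grid $k$ into $G$. Put $p_k=p'\varphi_k$. Then
$$p_0(z)\in R_2\quad\Longrightarrow\quad p_k(z)\in V\text{ for all but at most }n\text{ values of }k\ge1. \tag{2}$$
For $z\notin W'$ this holds because $z$ lies in $G$ and is fixed.

**Step 4: joint control.** Put $\Pi=X_0\times X_1^m$, with the maximum metric. Write
$$p=(p_0,\dots,p_m):Z\to\Pi,\qquad U=(\mathrm{id},u,\dots,u):X_0\to\Pi .$$
Each $p_k$ with $k\ge1$ is $\delta^+$-homotopic over $B$ to $up_0$. Perform these homotopies one coordinate at a time. For a suitable bound $\beta=\delta^+$, the resulting homotopy $p\simeq Up_0$ stays in the compact set $\Omega\subset\Pi$ defined by:

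- $d(f_0x_0,f_1x_k)\le\beta$ for all $k\ge1$;
- if $x_0\in\operatorname{int}R_2$, at most $n+1$ of $x_1,\dots,x_m$ lie outside $\overline V$.

Embed $\Pi$ in Euclidean space. Take a small compact polyhedral neighbourhood of $\Omega$, let $C$ be its component containing $U(X_0)$, and let $c:C\to\Pi$ be given by a neighbourhood retraction. Choose the neighbourhood so small that every $x\in c(C)$ satisfies $d(f_0x_0,f_1x_k)<2\beta$ and
$$x_0\in R_1\quad\Longrightarrow\quad d(x_k,v)<\eta/2\text{ for all but at most }n+1\text{ values of }k\ge1. \tag{3}$$
Neither $\Omega$ nor $C$ depends on $\mu$. The homotopy shows that
$$\sigma:=U_*\kappa[X_0]=p_*\kappa[Z]\in H_n(C;\mathbb L).$$
Since $p|N$ is $\mu^+$-close to $Ua$, it is $\mu^+$-fine over $C$ of class $\sigma$.

**Step 5: creating a web.** The joint map $p$ need not have any lifting property. We now alter its coordinates by homeomorphisms so that a skeleton of $C$ lifts.

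Choose a skeleton $s_0:S_0\to Z$ that is $UV^1(\mu)$ over $C$. Extend $ps_0$ to a $\mu$-skeleton $t:S\to C$. Each $p_k$ is a $\mu^+$-equivalence, so there are maps $e_k:S\to Z$ extending $s_0$ with $p_ke_k$ within $\mu^+$ of the $k$-th coordinate of $ct$. They are $\delta^+$-close over $B$. Choose $\delta^+$-homotopies $H_k:e_0\simeq e_k$ over $B$, rel $S_0$.

Let $\Delta=\{(r,r'):0\le r\le r'\le1\}$. We construct ENRs
$$Z=Y_0\subset Y_1\subset\dots\subset Y_m=Y,$$
a map $\pi:Y\to\Pi$ extending $p$, and maps $\iota_l:S\to Y_l$ with
$$\pi\iota_l=(p_0e_0,\,p_1e_1,\dots,p_le_l,\,p_{l+1}e_0,\dots,p_me_0). \tag{4}$$
There will also be homotopies $J_l:\iota_{l-1}\simeq\iota_l$ along which only coordinate $l$ changes.

Start with $\iota_0=e_0$. At stage $l$, let $\gamma_l:S\times I\to Y_{l-1}$ run backwards through $J_{l-1},\dots,J_1$ and then forwards through $H_l$. Attach $S\times\Delta$ along its diagonal by $\gamma_l$ to obtain $Y_l$. Define
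$$\pi_k(s,r,r')=\pi_k\gamma_l(s,r)\quad(k\ne l),\qquad \pi_l(s,r,r')=\pi_l\gamma_l(s,r').$$
Put $J_l(s,r')=(s,0,r')$ and $\iota_l(s)=(s,0,1)$. Then (4) holds.

The space $Y$ deformation retracts to $Z$. For $s\in S_0$, the map $\pi$ is constant on the triangles over $s$. Thus $\iota_m|S_0$ is homotopic to $s_0$ with zero control over $\Pi$. Since the $H_k$ are small over $B$,
$$d(f_0\pi_0,f_1\pi_k)<\delta^+\quad\text{on }Y. \tag{5}$$

Apart from at most two indices $k\ge1$, the coordinates of any point of $Y$ agree with those of some $p(z)$ or some $\pi\iota_l(s)$. Suppose its zeroth coordinate lies in $R$. By (2), (3) and (4), at most $n+(n+1)+2<m$ of the other coordinates are at distance at least $\eta$ from $v$. Hence
$$\pi_0(y)\in R\quad\Longrightarrow\quad d(\pi_k(y),v)<\eta\text{ for some }k\ge1. \tag{6}$$

**Claim.** *There is a homotopy equivalence $q:Z\to Y$ that is $UV^2(\mu^+)$ over $\Pi$ and is the inclusion on $N$. Each $\pi_kq$ is $\mu^+$-close to $p_k$ composed with a homeomorphism of $Z$ fixing $N$.*

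We construct such maps $q_l:Z\to Y_l$ inductively, starting with $q_0=\mathrm{id}$. By Lemma 3.1 and general position, there is an embedding $\Gamma:S\times I\to Z^\circ$ with $q_{l-1}\Gamma$ $\mu^+$-homotopic to $\gamma_l$. We may assume that it extends to an embedding of a neighbourhood of $F\times I$ in $\mathbb R^n$, where $F$ is a very thin regular neighbourhood of $S$ in $\mathbb R^{n-1}$.

Write $F$ as a mapping cylinder with retraction $\rho:F\to S$. Let $w:F\to[0,1]$ be the cylinder coordinate, equal to $0$ on $\partial F$ and $1$ on $S$. Choose a homeomorphism $\theta$ of $I$ with $\theta(r)>r$ for $0<r<1$, such that
$$\Delta_\theta=\{r\le r'\le\theta(r)\}$$
is nearly all of $\Delta$. Put $\theta_w=(1-w)\,\mathrm{id}+w\theta$. On $F\times I$ define
$$\phi(x,r)=(x,\theta_{w(x)}(r)),\qquad \psi(x,r)=(\rho(x),r,\theta_{w(x)}(r))\in S\times\Delta_\theta .$$
The first map extends by the identity to a homeomorphism of $Z$. The second extends to a homotopy equivalence
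$$\psi:Z\to Z\cup_\Gamma(S\times\Delta_\theta).$$
To extend it, stretch the complement of $F\times I$ homeomorphically over the complement of $S\times I$, moving points only slightly and only near $F\times I$.

The point inverses of $\psi$ are points, cones, or copies of $\rho^{-1}(s)\cap\partial F$. The last are $(n-5)$-connected, because $S$ has codimension at least $n-3$ in $F$. Since $n\ge7$, the map $\psi$ is $UV^2$ with arbitrarily small control.

Extend $q_{l-1}$ to $q^+:Z\cup_\Gamma(S\times\Delta_\theta)\to Y_l$. Use a narrow strip along the diagonal for the homotopy $q_{l-1}\Gamma\simeq\gamma_l$, and stretch the remainder over $S\times\Delta$. Up to a $\mu^+$-equivalence, $q^+$ is a pushout of $q_{l-1}$. It is therefore a homotopy equivalence and is $UV^2(\mu^+)$ over $\Pi$.

Put $q_l=q^+\psi$. The formulas show that, up to $\mu^+$,
$$\pi_kq_l=\pi_kq_{l-1}\quad(k\ne l),\qquad \pi_lq_l=\pi_lq_{l-1}\phi .$$
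There are only $m$ stages, so the claim follows.

**Step 6: passing to a limit.** Control $Z$ over $\Pi$ by $\pi q$. Lift $\iota_m$ through $q$, up to a $\mu^+$-homotopy, to $\tau:S\to Z$. By (4), $(t,\tau)$ is a $\mu^+$-web.

Suppose $b:N'\to Z$ is a map of a twisted block such that $pb$ is $\mu^+$-fine over $C$ of class $\sigma$. By the choice of $s_0$, the map $b$ is $\mu^+$-homotopic over $C$ to $s_0\lambda$ for some $\lambda:N'\to S_0$. Then $t\lambda$ is $\mu^+$-fine of class $\sigma$, and
$$q\tau\lambda\simeq b:N'\to Z\subset Y \tag{7}$$
by a $\mu^+$-homotopy over $\Pi$. We apply this observation twice.

First take $b$ to be the inclusion of $N$. Since $b=q|N$, we can lift (7) through $q$ on the spine. By thinness, the web carries $N$.

Next use (3.0) to choose a $\nu$-fine map $b:N'\to Z$ of class $\kappa[Z]$, where $\nu$ is arbitrarily small and is chosen after $Y$. Step 4 shows that $pb$ has class $\sigma$. Embed $N'$ in $Z^\circ$ by a map $\mu^+$-homotopic to $\tau\lambda$. The web carries this block too.

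Lemma 6.1 gives $e:Z'\to Z$, where $Z'$ has block $N'$ and $D(Z',Z)<\mu^+$ over $\Pi$. By (7) and Lemma 3.4, $qe$ is $\mu^+$-homotopic over $\Pi$ to a $\nu^+$-model $Z'\to Y$ of class $\kappa$. Proposition 4.3 now gives a $\kappa$-sphere $X$ and a map $g:X\to Y$. For small $\nu$, the approximations of $X$ are within $\mu^+$ of $(Z,\pi q)$ over $\Pi$.

Put $g_k=\pi_kg$. By the claim and Steps 1–3, $(Z,\pi_kq)$ is within $\mu^+$ of $Z_0$ over $X_0$ when $k=0$, and of $Z_1$ over $X_1$ when $k\ge1$. So $|g_k|<\mu^+<\eta$ for small $\mu$. The two conclusions of the theorem follow from (5) and (6). ∎

## 7. Proof of Theorem A

### The tower

We construct $\kappa$-spheres $E_0\leftarrow E_1\leftarrow\cdots$ satisfying Lemma 4.2 with $\varepsilon_l=2^{-l}$. Once $E_i$ and its metric are fixed, choose $\delta_i\le2^{-i}$ so that Theorem 6.2, with $B=E_i$ and $\delta=\delta_i$, has error less than $2^{-i}$.

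We also keep a list of maps between the $E_i$. It contains the identities and is closed under precomposition with bonding maps. Only finitely many listed maps have any given source. We maintain the condition that every listed map with target $E_i$ has size less than $\delta_i$.

A *task* is a listed map $f:E_j\to E_i$ together with a point $v$ in a fixed countable dense subset of $E_j$. Each stage creates countably many tasks, so we can schedule them so that each is eventually performed.

To perform $(f,v)$ at stage $l\ge j$, apply Theorem 6.2 to the projection $f_0:E_l\to E_i$ and to $f_1=f$. Take
$$R=f_0^{-1}\big(\overline B(f(v),\delta_i/2)\big).$$
Call the resulting space $E_{l+1}$, use $g_0$ as the bonding map, and add $g_1,\dots,g_m:E_{l+1}\to E_j$ to the list. Choose $\eta<\delta_j$ so small that $g_0$ is a $2^{-l}$-equivalence and precomposition with $g_0$ preserves the size condition. This is possible by (1). Then remetrize $E_{l+1}$ as in Lemma 4.2.

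Let $X$ be the inverse limit, with maps $r_j$ and $s_j$ as in that lemma. It is an ENR homotopy equivalent to $S^n$. Composing approximations of $E_j$ with $s_j$ gives arbitrarily fine approximations of $X$ of class $\kappa$. By Lemma 4.4, $X$ is a homology manifold of index $1+8\kappa$.

### Producing homeomorphisms

**Lemma 7.1.** *For every listed $f:E_j\to E_i$ there is a homeomorphism $\gamma$ of $X$ with $d(r_i\gamma,fr_j)=O(2^{-i})$. The constant is universal.*

*Proof.* The completed tasks give, inductively, listed maps $F_k:E_{i_{k+1}}\to E_{i_k}$ with
$$d(F_kF_{k+1},\text{projection})<2^{-i_k}.$$
Here $i_0=i$, and $F_0$ is $f$ precomposed with a projection.

Projections do not increase distances, so precomposing with one does not worsen the modulus of continuity. Before choosing $F_{k+1}$, we may therefore increase $i_{k+1}>i_k$ until $F_k$ takes points within $A2^{-i_{k+1}}$ to points within $2^{-i_k}$. Here $A$ is a sufficiently large universal constant.

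Put $G_k=s_{i_k}F_kr_{i_{k+1}}:X\to X$. Lemma 4.2 gives
$$d(G_kG_{k+1},\mathrm{id})=O(2^{-i_k}).$$
By the choice of $i_{k+1}$, both $G_k$ and $G_{k+2}$ are within $O(2^{-i_k})$ of $G_kG_{k+1}G_{k+2}$. The even and odd subsequences therefore converge uniformly to mutually inverse maps. The even limit is within $O(2^{-i})$ of $G_0$, as required. ∎

### Transitivity

Suppose $d(x,y)<\delta_i/4$. For any $j\ge i$, choose $v$ in the dense subset of $E_j$ within $\min(2^{-j},\delta_i/4)$ of $r_jx$. Consider the task consisting of the projection $E_j\to E_i$ and $v$, performed at stage $l$.

Then $r_ly\in R$. By Theorem 6.2(2), some listed $g_k$ sends $r_{l+1}y$ within $2^{-j}$ of $v$. Lemma 7.1 and Theorem 6.2(1) give a homeomorphism $\gamma$ with
$$d(\gamma y,x)=O(2^{-j}),\qquad d(\gamma,\mathrm{id})=O(2^{-i}).$$
Since $j$ is arbitrary, we have proved:

**(∗)** For every $\varepsilon>0$ there is $\vartheta(\varepsilon)>0$ such that, if $d(x,y)<\vartheta(\varepsilon)$, then $y$ can be moved arbitrarily close to $x$ by a homeomorphism within $\varepsilon$ of the identity.

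Give $\operatorname{Homeo}(X)$ the complete metric $d(\alpha,\beta)+d(\alpha^{-1},\beta^{-1})$. For sufficiently close $x$ and $y$, start with $\alpha=\beta=\mathrm{id}$ and modify $\alpha$ and $\beta$ alternately.

At round $k$, suppose $d(\alpha y,\beta x)<\vartheta(\varepsilon_k)$. Here $\varepsilon_k$ is so small that composing the map about to be modified with a homeomorphism within $\varepsilon_k$ of the identity changes it by less than $2^{-k}$. First choose $\varepsilon_{k+1}$ in the same way for the other map. Then use (∗) to arrange
$$d(\alpha y,\beta x)<\min(\vartheta(\varepsilon_{k+1}),2^{-k}).$$

Both sequences converge to homeomorphisms, and the limits satisfy $\alpha y=\beta x$. Thus the orbits of $\operatorname{Homeo}(X)$ are open. Since $X$ is connected, there is only one orbit.

For $\kappa\ne0$ the Quinn index is not $1$, so $X$ is not a manifold. ∎

## References

- **[AF]** S. Adams-Florou, *Homeomorphisms, homotopy equivalences and chain complexes*, PhD thesis, Edinburgh, 2012; arXiv:1205.3024.
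- **[BB]** R. H. Bing and K. Borsuk, *Some remarks concerning topologically homogeneous spaces*, Ann. of Math. 81 (1965), 100–111.
- **[BFM]** J. Bryant, S. Ferry and W. Mio, *$UV^k$-mappings on homology manifolds*, Algebr. Geom. Topol. 13 (2013), 2141–2170.
- **[BFMW]** J. Bryant, S. Ferry, W. Mio and S. Weinberger, *Topology of homology manifolds*, Ann. of Math. 143 (1996), 435–467; erratum, Ann. of Math. 200 (2024). Announcement: Bull. Amer. Math. Soc. 28 (1993), 324–328.
- **[DV]** R. Daverman and G. Venema, *Embeddings in Manifolds*, Amer. Math. Soc., 2009.
- **[FP]** S. Ferry and E. K. Pedersen, *Epsilon surgery theory*, London Math. Soc. Lecture Note Ser. 227 (1995), 167–226.
- **[HLWW]** F. Hebestreit, M. Land, M. Weiss and C. Winges, *Homology manifolds and euclidean bundles*, arXiv:2406.14677.
- **[HR]** F. Hegenbarth and D. Repovš, *The Bryant–Ferry–Mio–Weinberger construction of generalized manifolds*, Geom. Topol. Monogr. 9 (2006), 17–32.
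- **[IS]** T. Irwin and S. Solecki, *Projective Fraïssé limits and the pseudo-arc*, Trans. Amer. Math. Soc. 358 (2006), 3077–3096.
- **[L]** R. C. Lacher, *Cell-like mappings and their generalizations*, Bull. Amer. Math. Soc. 83 (1977), 495–552.
- **[LV]** M. Land and M. Volpe, *Homology manifolds via six functor formalisms*, arXiv:2607.00236.
- **[PQR]** E. K. Pedersen, F. Quinn and A. Ranicki, *Controlled surgery with trivial local fundamental groups*, in *High-Dimensional Manifold Topology*, World Scientific, 2003; arXiv:math/0111269.
- **[Q]** F. Quinn, *An obstruction to the resolution of homology manifolds*, Michigan Math. J. 34 (1987), 285–291.
- **[R]** A. Ranicki, *Algebraic $L$-theory and Topological Manifolds*, Cambridge Univ. Press, 1992.
- **[V]** V. Valov, *Homogeneous metric ANR-compacta*, arXiv:2003.06907; *Homogeneous locally compact spaces*, arXiv:2401.00341.
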